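\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{conjB}{Conjecture B}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\uueg}{\underline{\underline E}G}
\newcommand{\uubg}{\underline{\underline B}G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}

\begin{document}

\title{A counterexample to the Juan-Pineda--Leary conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\uueg$ denote the classifying space of a group $G$ for its virtually cyclic subgroups. We construct a group $G$ with a finite aspherical presentation in which every element is conjugate to a power of one of two fixed elements. It is not virtually cyclic, and it has a finite $2$-dimensional model for $\uueg$. This disproves a conjecture of Juan-Pineda and Leary in the lowest possible dimension. It also disproves a conjecture of von Puttkamer and Wu and answers a question of L\"uck--Reich--Rognes--Varisco. The orbit space $\uubg$ is a finite complex that is not contractible.
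\end{abstract}

\maketitle

\section{Introduction}

In this paper, we study finiteness of the classifying space for the family of virtually cyclic subgroups. For a family $\mathcal F$ of subgroups of $G$, a model for $E_{\mathcal F}G$ is a $G$-CW-complex in which the members of $\mathcal F$ have contractible fixed sets and no other subgroup fixes a point. The model is \emph{finite} if its cells fall into finitely many orbits. We write $\uueg$ for the family of virtually cyclic subgroups, $E_{\mathcal Cyc}G$ for that of cyclic subgroups, and $\uubg=\uueg/G$.

\begin{conjA}[{Juan-Pineda and Leary \cite[Conjecture 1]{JPL}}]
Only virtually cyclic groups have a finite model for $\uueg$.
\end{conjA}

The conjecture holds for hyperbolic groups \cite{JPL} and elementary amenable groups \cite{KMN,GW}. Von Puttkamer and Wu proved it for one-relator, acylindrically hyperbolic, $3$-manifold and CAT(0) cube groups \cite{vPW1}, for linear groups \cite{vPW2} and for Artin groups \cite{vPW3}. Barnea, Camina, Ershov and Lewis proved it for all residually finite groups \cite{BCEL}.

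Most of these proofs use only property BVC, which asks for finitely many virtually cyclic subgroups whose conjugates contain all the others. Osin's finitely generated torsion-free groups with two conjugacy classes \cite{Os} have BVC, and so do certain finitely generated groups $H\rtimes\Z$ \cite[Theorem III]{vPW2}. Finite presentability was expected to exclude such examples.

\begin{conjB}[{von Puttkamer and Wu \cite[Conjecture B]{vPW1}}]
Among finitely presented groups, only the virtually cyclic ones have BVC.
\end{conjB}

We show that both conjectures are false.

\begin{thmA}
There is a finite aspherical $2$-complex whose fundamental group $G$ has two malnormal infinite cyclic subgroups $\langle a\rangle$ and $\langle t\rangle$ such that every nontrivial element of $G$ is conjugate into exactly one of them.
\end{thmA}

\begin{thmB}
The group $G$ is not virtually cyclic and has a finite $2$-dimensional model for $\uueg$. The dimension is optimal: a group with a finite model of dimension at most one is virtually cyclic.
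\end{thmB}

L\"uck, Reich, Rognes and Varisco asked whether a group with a model of finite type for $E_{\mathcal Cyc}G$ must be finite, cyclic or infinite dihedral (\cite[Question 4.9]{LRRV}, as amended in \cite{vPW2}). Another question, stated in \cite[Question C]{vPW3} and originating in \cite[Remark 17]{JPL}, is whether $\uubg$ must be contractible once it has the homotopy type of a finite complex.

\begin{corC}
Both questions have a negative answer.
\end{corC}

The first non-hyperbolic groups of type $F$ without Baumslag--Solitar subgroups were obtained by Italiano, Martelli and Migliorini from fibered hyperbolic $5$-manifolds \cite{IMM}. Our group is a $2$-dimensional example.

\begin{corD}
The group $G$ is not hyperbolic and has no Baumslag--Solitar subgroup.
\end{corD}

The group $G$ is an ascending HNN extension of a group $P$ along an endomorphism $\varphi$. The generators of $P$ are the configurations of a Turing machine. We glue the presentation complex to itself along mirrors, so that each cell forgets a fixed fraction of the data describing it. The machine is programmed to reproduce the glued complex inside the original one. This defines $\varphi$. Since $\varphi$ shortens descriptions, its mapping torus collapses to a finite complex. The machine is also free to impose a computable list of further relations, and we use these to make every element conjugate to a power of $a$ or $t$. The main work is to find such a list without collapsing the group or enlarging centralizers.

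Several ideas are borrowed. Self-simulation through Kleene's recursion theorem follows the fixed-point tilings of Durand, Romashchenko and Shen \cite{DRS}. The gluing is a variant of Davis's reflection trick and his construction of buildings \cite{Da}. Merging conjugacy classes by stable letters goes back to \cite{HNN}. Ascending HNN extensions are used to gain finiteness properties in \cite{BDM,OS} and recently in \cite{FFZ,BM}. Related constructions, which we do not use, are Sapir's aspherical Higman embedding \cite{Sap} and the infinite finitely presented periodic group of \cite{OA}.

\section{Review on Classifying Spaces, Cube Complexes and Marked Groups}

In this section we collect the facts that we use. The first is standard, compare \cite{JPL,LW}.

\begin{lem}\label{model}
Let $G=\pi_1N$ for a finite aspherical $2$-complex $N$. Suppose that $C_1,\dots,C_n$ are malnormal infinite cyclic subgroups and that each nontrivial element is conjugate into exactly one of them. Then $\uueg=E_{\mathcal Cyc}G$ has a finite $2$-dimensional model, whose quotient is $N$ with $n$ discs attached.
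\end{lem}

\begin{proof}
Represent a generator of $C_i$ by an edge loop. For each coset $gC_i$, attach a cone to $\widetilde N$ along the corresponding line. The result is contractible, the action is free off the cone points, and each nontrivial element fixes exactly one cone point. Since $G$ is torsion-free, its virtually cyclic subgroups are cyclic.
\end{proof}

We use Gromov's link condition and the basic theory of hyperplanes \cite{BH,Sag}. Distances and geodesics are combinatorial unless stated otherwise.

\begin{thm}\label{cubes}
Let $\Sigma$ be a finite-dimensional CAT(0) cube complex.
\begin{enumerate}[(a)]
\item \cite{Sag} An edge path is geodesic if and only if it crosses no hyperplane twice. Any edge path can be made geodesic by pushing it across corners of squares and removing backtracks. The edges at a vertex $x$ whose hyperplanes separate $x$ from a given vertex span a cube.
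\item \cite{Ha} Suppose that no power of an automorphism inverts a hyperplane. Then it fixes a vertex, or it translates a geodesic line (an \emph{axis}) through each vertex of minimal displacement.
\item \cite[Theorem 3.1]{Ge} There is a constant $\delta$ such that $\Sigma$ is $\delta$-hyperbolic whenever each isometrically embedded grid $[0,p]\times[0,q]$ has $\min(p,q)\le6$.
\end{enumerate}
\end{thm}

A flag complex is \emph{flag-no-square} if it has no induced $4$-cycle. This property passes to covers.

\begin{thm}[Dranishnikov \cite{Dr}, see also \cite{PS}]\label{dran}
There is a fixed symmetric subdivision of the triangle, compatible with halving edges, which makes every $2$-dimensional simplicial complex flag-no-square.
\end{thm}

A \emph{marked group} is a quotient of the free group on a fixed countable alphabet. We identify it with its word problem, so that sequences of marked groups form a closed subset of a Cantor space. A subset of this space is \emph{effectively closed} if its complement is a recursively enumerable union of cylinders. Suppose that an algorithm with an oracle halts and answers yes for every oracle in an effectively closed set. By compactness this is detected by a finite search: enumerate the cylinders of the complement and those on which the algorithm answers yes, until they cover the space. We then say that the answer has been \emph{confirmed} on the set.

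\section{A Complex Containing Its Own Compression}

In this section we construct the group $G$ from an algorithm $\cA$ that prints relations. The algorithm is specified in Section \ref{final}.

\subsection{The complex of a machine}

Let $m$ and $K$ be integers, to be chosen in Lemmas \ref{registers} and \ref{program}. Our machine is deterministic and has $2m$ tapes. A tape holds a binary word between two end markers and has one head. Each state uses one tape and has four instructions, one for each symbol that can be scanned. An instruction names the next state, and may move the head or overwrite, insert or delete one bit. A halting state does nothing and leads to itself. By inserting idle states we arrange that at most eight instructions lead to any state. There is a start state $(\varepsilon,j)$ for each sequence $\varepsilon$ of one to four signs and each position $j$ in it.

The tapes are paired into $m$ \emph{registers}. The \emph{shape} of a register consists of its two lengths and head positions. To \emph{rewrite} a register is to replace it by one of the same shape, and to \emph{erase} it is to keep only its shape. A binary word is \emph{loaded} by cutting it into $2m-1$ consecutive pieces, of non-increasing lengths differing by at most one, and writing these on the first $2m-1$ tapes. The last tape is left empty, and all heads are at the left. Put
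\[
\Theta(n)=2^{\lceil\log_2(n+K)\rceil^2}.
\]

Let $X$ be the following $2$-complex with one vertex $o$.
\begin{itemize}
\item There is an edge for each triple (state, clock, registers), where the \emph{clock} is any integer $\ge0$. Edges with clock $0$ are \emph{roots}.
\item For each edge with positive clock, a \emph{bigon} identifies it with the edge obtained by executing one instruction and lowering the clock by one.
\item For each $\varepsilon$ and each loaded word, with longest tape of length $n$, there is a \emph{polygon} with boundary $\prod_j e_j^{\varepsilon_j}$. Here $e_j$ has state $(\varepsilon,j)$, clock $\Theta(n)$ and the given tapes.
\end{itemize}
Each edge and $2$-cell is determined by a \emph{label} (type, clock, registers). The type is the state, the instruction or $\varepsilon$, respectively. A bigon takes the clock and registers of its first edge. The \emph{size} of a label is the maximum of its clock and its tape lengths. Its \emph{level} is the least $n$ such that the tapes have length at most $n$ and the clock is at most $\Theta(n)$. Its \emph{weight} $\omega$ is the least $i\ge1$ such that its size is at most $s_i$, where $s_1=2$ and $s_{i+1}=2^{4ms_i}$. Only finitely many cells have a given level or weight.

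A $2$-cell is \emph{small} if its level is at most $K$. Let $X^\circ$ be $X$ without its small open $2$-cells.

\subsection{Gluing along mirrors}

A neighborhood of $o$ in $X^\circ$ is the cone on the link $\Lambda$. The cells of $\Lambda$ inherit labels, with types that also record the end or corner in question. Let $\Lambda'$ be the quotient graph obtained by erasing registers $1$ and $2$ at every vertex, and erasing at every edge the first of these two registers that its instruction (if any) does not use. Replace the cone on $\Lambda$ by the cone on $\Lambda'$ and call the result $X'$. We call its cone point $o$ the \emph{apex}. The natural map $X^\circ\to X'$ is a homotopy equivalence, with homotopy inverse the map collapsing the cone.

The $2$-cells of $X'$ are triangles and truncated polygons with at most eight sides. Subdivide $X'$ barycentrically several times and apply Theorem \ref{dran}. This gives a flag-no-square complex $\Delta$. Each simplex other than $o$ inherits a label, whose type also records its position in a model cell. There are finitely many types. Adjacent vertices other than $o$ have different types, and their sizes differ by at most one. Every vertex other than $o$ has a finite star. The \emph{length} of an edge of $\Delta$ is the largest weight of an endpoint other than $o$.

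Fix an integer $r$ with the following property: if two simplices of an all-right spherical $2$-complex are at distance less than $\pi$, then any two of their vertices are joined by a path of at most $r$ edges. Put $\lambda=(r+2)^2$.

We use the cubical structure on the cone over $\Delta$ that has a cube $[\sigma,\tau]$ for each pair of possibly empty simplices $\sigma\subseteq\tau$. The cubes with $\sigma\ne\emptyset$ subdivide $\Delta$. Those with $v\in\sigma$ form the \emph{mirror} of the vertex $v$.

\begin{lem}\label{fine}
The number of subdivisions can be chosen, independently of $m$, $K$ and the machine, so that the following hold.
\begin{enumerate}[(a)]
\item A closed edge path of length $l$ in $\Delta$ is homotopic in $X^\circ$ to an edge loop of total weight at most $l/(24(\lambda+2))$. If the path is based at $o$, then so is the homotopy.
\item In any cover of $\Delta$, distinct lifts of $o$ are more than $r$ edges apart.
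\item Each $2$-cell of $X'$ contains at least two squares outside the mirrors of the vertices of any given simplex.
\end{enumerate}
\end{lem}

\begin{proof}
The collapsing map $X'\to X^\circ$ is Lipschitz on the finitely many model cells. So the images of the edges of $\Delta$ have Euclidean length at most some $\mu$, which we can make as small as we wish. Parts (b) and (c) hold for every sufficiently fine subdivision.

For (a) we use the Federer--Fleming argument. In each $2$-cell, push the path radially to the boundary from a point. By averaging over the point, this multiplies the Euclidean length in that cell by at most an absolute constant. In each edge, choose a point whose number of crossings is at most the Euclidean length of the path in that edge, and push away from it. An edge of the original path contributes only to edges of $X^\circ$ whose weight is at most twice its length. Hence the total weight is $O(\mu l)$.
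\end{proof}

\begin{lem}\label{registers}
For a suitable $m$, independent of $K$ and the machine, each vertex $v\ne o$ of $\Delta$ can be given a register $i(v)\ge3$, depending only on its type, such that:
\begin{enumerate}[(a)]
\item adjacent vertices get different registers;
\item register $i(v)$ is the same in all labels of the closed star of $v$, and rewriting it simultaneously in these labels maps this star isomorphically onto the star of a vertex.
\end{enumerate}
\end{lem}

\begin{proof}
The simplices around vertices of a given type involve at most twelve instructions. Any register $i\ge3$ used by none of them satisfies (b). Indeed, passing to faces does not alter it, and whether a label belongs to a cell of $X^\circ$ depends only on its type, clock, shapes and scanned symbol. The number of types adjacent to a given type is bounded in terms of the subdivision alone. For large $m$ we can therefore choose the registers greedily.
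\end{proof}

Identify each cube $[\sigma,\tau]$ with all cubes obtained from it by rewriting the registers $i(v)$ for $v\in\sigma\setminus\{o\}$. These identifications are compatible with passing to faces. Let $\widehat Y$ be the resulting cube complex, and let $Y\subset\widehat Y$ be the image of $\Delta$. An edge or square of $Y$ is labeled by the label of $\tau$ with these registers erased, and with a type that also records $\sigma$.

The point of the construction is that \emph{every edge and square of $Y$ has an erased register}. This is clear unless $\sigma=\{o\}$, and in that case $\tau$ lies in the cone on $\Lambda'$.

\subsection{The program}

Consider the following presentation. Its generators are the edges of $Y$, two symbols $a,c$, and \emph{reserve letters} $z_1,z_2,\dots$. Its relators are the boundaries of the squares of $Y$ and the words printed by $\cA$, which have length at most four. The algorithm $\cA$ receives $K$ and the instruction table of the machine as input.

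We give generators and relators distinct binary \emph{codes}. The code of a cell of $Y$ is a prefix-free header, giving its type, clock and shapes in binary, followed by the contents of its unerased tapes. The code of $z_i$ is a tag followed by $i$. The code of a relator printed by $\cA$ is a tag followed by the time of printing in unary.

\begin{lem}\label{program}
For large $K$ there is a machine with the following properties.
\begin{enumerate}[(a)]
\item Started in state $(\varepsilon,j)$ on a loaded word $w$ with longest tape of length $n$, it halts within $\Theta(n)$ steps. If $w$ is the code of a relator with signs $\varepsilon$, it halts in a state \textsf{yes} with the code of the $j$th generator of that relator loaded. Otherwise it halts in a state $\textsf{no}_{\varepsilon,j}$ with $w$ loaded.
\item Let $n\ge K$. If a square of $Y$ has level at most $n+1$, then the polygon of its code, and all cells in the computations starting at its sides, have level less than $n$. The same holds for the root carrying the code of an edge of $Y$ of level at most $n+1$.
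\end{enumerate}
\end{lem}

\begin{proof}
As in the proof of Kleene's recursion theorem (compare \cite[Section 2.3]{DRS}), the machine begins by printing $K$ and its own instruction table on the last tape. This needs $O(\log K)$ instructions, and the rest of the program is fixed. From the table it computes the types, their incidences and the registers $i(v)$, in time polynomial in $\log K$.

To recognize the code of a square, the machine inspects the header, the length of $w$ and at most one further bit. To turn it into the code of a side, it replaces the header, edits at most one bit and deletes the contents of some tapes. It does this one bit at a time, rebalancing the $2m-1$ pieces after each edit and keeping headers and pointers on the last tape. For a code of the other kind, it simulates $\cA$ for the number of steps written in unary. The running time is at most $(n+K)^d$ with $d$ independent of $K$. This is at most $\Theta(n)$ once $K\ge2^d$, proving (a).

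In (b) the header has length $O(\log^2n)$. Since a register is erased, the words involved have length at most $(2m-2)(n+1)+O(\log^2n)$. They are spread over $2m-1$ tapes, and the last tape uses space polynomial in $\log n$. For large $K$ all tapes thus have length at most $n-1$, and the clocks are at most $\Theta(n-1)$.
\end{proof}

Since clocks decrease, collapsing the bigons identifies every edge of $X$ with a root and is a homotopy equivalence. A rejected polygon then has sides that occur nowhere else, so we collapse it together with its last side. The remaining roots are our \emph{letters}. We obtain the complex of the presentation above, with some additional free generators. The edges of $Y$ are called \emph{$Y$-letters}. Letters that are neither $Y$-letters nor reserve letters, such as $a$ and $c$, are \emph{spare}.

An edge $e$ becomes a word of at most three letters, each of size at most twice that of $e$. Hence Lemma \ref{fine}(a) gives
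\begin{equation}\label{short}
\text{a loop of length $l$ in $\Delta$ is represented by a word of weight at most } \frac{l}{4(\lambda+2)}.
\end{equation}

Let $f$ be the cellular map
\[
X^\circ\to\Delta\to Y\to Y/Y^{(0)}\to X,
\]
where the last arrow sends an edge to its letter, and a square to its polygon together with the four strips of bigons. By Lemma \ref{program}(b),
\begin{equation}\label{level}
\text{for $n\ge K$, the map $f$ sends cells of level $\le n$ into cells of level $<n$.}
\end{equation}
For a word $w$ we write $\varphi(w)$ for the word in $Y$-letters given by $f$.

\subsection{The group $G$}

The algorithm $\cA$ will introduce each reserve letter exactly once, in a sequence of \emph{stages} $s=1,2,\dots$. There are four kinds of stages. In each, $h$ is a word in $Y$-letters, spare letters and previously introduced letters.
\begin{itemize}
\item[(F)] A new letter, with no relation.
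\item[(D)] A new letter $z$, with the relation $z=h$.
\item[(H)] A new letter $z$, with the relation $zhz^{-1}=a$, where $\chi(h)=1$.
\item[(C)] A \emph{cycle} of new letters $x_i$, $i\in\Z/n$, with the relations $x_i=h_i\varphi(x_{i+1})$, where $h_0=h$ and $h_i=1$ for $i\neq0$.
\end{itemize}
Stages (D) and (C) only define new letters in terms of old ones. The homomorphism $\chi$ to $\Z$ sends $a$ and $c$ to $1$, is determined by the relations on the letters of stages (D) and (C), and vanishes on all other letters. A relation of length more than four is cut into triangles before being printed. Its diagonals are reserve letters, which we regard as introduced by stages (D) directly afterwards. This does not affect homotopy types.

For $0\le\ell\le\infty$, let $X_\ell$ be $X$ with discs attached along $f^j(\partial\rho)$ for all small cells $\rho$ and $j\ge1$, and along $f^j(c)$ for $0\le j<\ell$. Put $P_\ell=\pi_1X_\ell$ and $P=P_\infty$. Let $M$ be obtained from $X$ by attaching a disc along $c$ and the cylinder $X^\circ\times[0,1]$, whose ends are glued by the inclusion and by $f$. Then
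\[
G:=\pi_1M=\langle P,t\mid tpt^{-1}=\varphi(p),\ p\in P\rangle .
\]
The \emph{degree} of an element of $G$ is its exponent sum in $t$. A stage (C) makes $ht^n=x_0t^nx_0^{-1}$ in $G$.

\begin{prop}\label{finite}
The complex $M$ deformation retracts to a finite $2$-complex $N$ of positive Euler characteristic. If $X_\infty$ is aspherical, then so is $N$.
\end{prop}

\begin{proof}
Let $N$ consist of $o$, the loop $t$, the edges $e$ of level at most $K+1$ together with the cells $e\times[0,1]$, the small cells, and the disc along $c$. This is a subcomplex by \eqref{level}. Its Euler characteristic is the number of small cells plus one. Add the remaining pairs $(e,e\times[0,1])$ in order of level, and then the pairs $(\rho,\rho\times[0,1])$ for the $2$-cells $\rho$ of $X^\circ$ in order of level. By \eqref{level} each addition is an elementary expansion.

The infinite cyclic cover of $M$ is a chain of copies of $X$, each with a disc along $c$, joined by cylinders. Take one copy together with the $j$ copies before it, and collapse the cylinders in turn. This gives $X$ with discs along $f^i(\partial\rho)$ for small $\rho$ and $1\le i\le j$, and along $f^i(c)$ for $0\le i\le j$. Thus a copy together with all those before it is homotopy equivalent to $X_\infty$. The cover is an increasing union of such subcomplexes.
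\end{proof}

\section{Groups Acting on Complexes of Chambers}

In this section we study the effect of the gluing on fundamental groups. Let $L$ be a quotient of $\pi_1\Delta$, and attach $2$-cells to $\Delta$ to get a complex $Z$ with $\pi_1Z=L$. Write $Y\cup Z$ for $Y$ with the same cells attached. Put $Q(L)=\pi_1(Y\cup Z)$, and let $\varphi\colon L\to Q(L)$ be the natural map.

\subsection{Chambers}

Let $\Delta_L$ and $Y_L$ be the covers of $\Delta$ and $Y$ with deck groups $L$ and $Q(L)$. The lifts of $\Delta\to Y$ to $Y_L$ are the \emph{chambers}. Coning each chamber to a new vertex, its \emph{center}, gives a simply connected cube complex $\Sigma(L)$ over $\widehat Y$. We orient its edges upwards by inclusion of simplices. An edge from $\sigma$ to $\sigma\cup\{v\}$ is a \emph{$v$-edge}. The type and size of $v$ are constant along a hyperplane. For $v=o$ we speak of \emph{apex hyperplanes}. All other hyperplanes are locally finite.

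\begin{prop}\label{chambers}
\begin{enumerate}[(a)]
\item The map $\varphi\colon L\to Q(L)$ is injective, and $Y\cup Z$ is aspherical if $Z$ is.
\item The complex $\Sigma(L)$ is CAT(0) and $\delta$-hyperbolic. Its chambers are embedded copies of $\Delta_L$. No apex hyperplane separates two centers.
\item Fix a base center. Among the chambers containing a given cell of $Y_L$, there is a unique one whose center is nearest to it. In a chamber $C$ other than the base chamber, the cells whose nearest chamber is not $C$ form the union $U_C$ of the mirrors of the vertices of a simplex. In particular $U_C$ is contractible.
\end{enumerate}
\end{prop}

\begin{proof}
A cube of $\widehat Y$ at the vertex $[\sigma]$ is specified by a simplex containing $\sigma$, a subset of $\sigma$, and a rewriting of $i(v)$ for each $v\ne o$ in that subset. So, by Lemma \ref{registers}, the link of $[\sigma]$ is the join of the link of $\sigma$ in $\Delta$ with one finite set for each $v\in\sigma$. This set consists of the downward $v$-edges, and is a single point if $v=o$. All links are therefore flag, and $\Sigma(1)$, the universal cover of $\widehat Y$, is CAT(0).

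Suppose that $\Sigma(L)$ is CAT(0). Let $z$ be a vertex over $[\sigma]$ and let $v\in\sigma$. We claim that each center is separated from $z$ by exactly one of the hyperplanes of the downward $v$-edges at $z$. There is at most one, since these edges span no square. Suppose that a geodesic from $z$ to a center crosses none of them. By the join decomposition, these edges can be moved parallel to themselves along the whole geodesic. This is impossible, as a center has no downward edge.

For $v=o$ the claim says that all centers lie below any apex hyperplane. The chambers containing $z$ correspond to the choices of one downward $v$-edge for each $v\in\sigma$, so exactly one of them is nearest to the base center. A chamber $C$ is that one precisely when $\sigma$ misses the simplex of directions at its center that point towards the base center. A cube $[\sigma,\tau]$ lies in the same chambers as its lowest vertex. This proves (c) whenever $\Sigma(L)$ is CAT(0).

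Apply this to the trivial quotient, and enlarge each chamber of $Y_1$ to a copy of the given complex $Z$. We get a cover of $Y\cup Z$, built by attaching copies of $Z$ successively along contractible subcomplexes. It is homotopy equivalent to a wedge of copies of $Z$, which proves (a). Consequently the link of a center of $\Sigma(L)$ is $\Delta_L$, and $\Sigma(L)$ is CAT(0) for every $L$.

Finally, the convex hull of a grid $[0,p]\times[0,q]$ is a product $I\times J$ with factors of diameter at least $p$ and $q$. Upward paths have length at most three. If any two upward edges of $I$ at a common vertex span a square, then $I$ has a unique top vertex by the diamond lemma, and $p\le6$. So if $p,q>6$, both factors have a vertex with two upward edges spanning no square. At the product vertex they give an induced $4$-cycle in the link of a possibly empty simplex of $\Delta_L$. This is impossible, and Theorem \ref{cubes}(c) applies.
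\end{proof}

\subsection{Asphericity}

In $Y\cup Z$, identify all vertices of $Y$, add a circle for each spare letter, and add the letters and relations of the first $s$ stages. Let $B_s(L)$ be the fundamental group, and let $\bar B_s(L)$ be the group obtained when $c$ is also killed. We omit $s$ when all stages are used. Both $B_0(L)$ and $\bar B_0(L)$ are free products of $Q(L)$ with a free group, of which $a$ is a basis element. By construction,
\begin{equation}\label{fixed}
P_0=B(P_0),\qquad P_{\ell+1}=\bar B(P_\ell),\qquad P=\bar B(P).
\end{equation}
The corresponding complexes are homotopy equivalent if we take $Z=Z_\ell$, the complex $\Delta$ with the $2$-cells of $X_\ell\setminus X^\circ$ attached.

\begin{prop}\label{aspherical}
Each $B_s(P_0)$ embeds in $P_0$, and $X_0$ is aspherical. If $X_\ell$ is aspherical and the word $h$ of each stage $s$ of kind \textup{(H)} has infinite order in $\bar B_{s-1}(P_\ell)$, then $X_{\ell+1}$ is aspherical.
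\end{prop}

\begin{proof}
The last statement follows from Proposition \ref{chambers}(a), since HNN extensions along infinite cyclic subgroups preserve asphericity. If $c$ is not killed, then $\chi(h)=\chi(a)=1$ shows that every stage (H) is such an extension. This gives the embeddings. By Mayer--Vietoris it also shows that, after collapsing bigons and rejected polygons, every $2$-cycle of $\widetilde X_0$ is a sum of cycles in copies of the universal cover of $Y\cup Z_0$.

Count a $2$-cell of $X$ once, and the disc along $f^j(\partial\rho)$ exactly $j+1$ times. Suppose that $\widetilde X_0$ has a nonzero $2$-cycle, and choose one whose support has least count. It yields a nonzero cycle of no larger count in the universal cover of $Y\cup Z_0$, whose chambers are now copies of $\widetilde Z_0$. Among the nearest chambers of its cells, let $C$ be one farthest from the base. The part of the cycle in $C\setminus U_C$ is a nonzero cycle relative to $U_C$, where $U_C$ is empty for the base chamber. It can be completed inside $U_C$ to a nonzero cycle of $C\simeq\widetilde X_0$.

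Each cell of $X^\circ$ in this new cycle accounts for at least two squares of the old one, by Lemma \ref{fine}(c). Each other cell comes from a disc whose count was larger by one. So the count has dropped, a contradiction. Thus $H_2(\widetilde X_0)=0$.
\end{proof}

\subsection{Commensurators and algorithms}

In a group $B$ containing $\varphi(L)$, call an element \emph{essential} if it is not conjugate into $\varphi(L)$. Let $E(g)$ denote the commensurator of $\langle g\rangle$.

\begin{defn}
The group $B$ is \emph{tame} if it is torsion-free, $\varphi(L)$ is malnormal, $E(g)$ is infinite cyclic for every essential $g$, and an oracle for the word problem of $L$ allows us to
\begin{enumerate}[(i)]
\item decide whether an element is trivial, lies in $\varphi(L)$, or is essential;
\item find a generator of $E(g)$ and decide whether $g,g'$ are conjugate, for essential $g,g'$;
\item solve $g^i=u$ and $g^ig'^j=u$ for integers $i,j$, where $u\in B$ and $g,g'$ are essential and do not commute.
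\end{enumerate}
\end{defn}

All algorithms below are uniform in $L$.

\begin{prop}\label{Qtame}
If $L$ is torsion-free, then $Q(L)$ is tame.
\end{prop}

\begin{proof}
The action on $\Sigma(L)$ preserves the orientation of edges and is free on $Y_L$. So edge stabilizers are trivial, and by Theorem \ref{cubes}(b) the essential elements are exactly those with an axis. In particular $Q(L)$ is torsion-free. An element fixing two centers has a power fixing a geodesic between them, so it is trivial. Hence $\varphi(L)$ is malnormal.

An edge path in $\Sigma(L)$ is described by its image in $\widehat Y$ together with a path in $\Delta$ for each passage through a center. The oracle lets us recognize backtracks and corners of squares, so we can compute geodesics by Theorem \ref{cubes}(a). The translation length of $g$ is an integer. It is approximated from above by $d(x,g^nx)/n$, and from below by $(d(x,g^{2n}x)-d(x,g^nx)-O(\delta))/n$. So we can compute it, and then find an axis by search. This gives (i) and solves $g^i=u$.

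Let $I,I'$ be geodesic segments, where $I$ crosses more than $2R$ non-apex hyperplanes. Suppose that $u$ moves the ends of $I$ to within $R$ of those of $I'$. Then some non-apex edge of $uI$ is dual to a hyperplane crossing $I'$, and is at bounded distance from $I'$. Such hyperplanes are convex and locally finite, and edge stabilizers are trivial. Therefore
\begin{equation}\label{wpd}
\text{all such $u$ lie in a finite set, which can be computed.}
\end{equation}
An axis crosses infinitely many non-apex hyperplanes, because only these separate centers. Axes with the same endpoints are at distance $O(\delta)$. So for essential $g,g'$, the elements carrying the endpoints of $g$ to those of $g'$ lie in $\langle g'\rangle F$ for a computable finite set $F$. This decides conjugacy. It also shows that $E(g)$ is virtually cyclic, hence cyclic. This group is generated by $g$ and the elements of $F$ commuting with $g$, and a single generator is found by search.

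If $g$ and $g'$ share one endpoint, then \eqref{wpd} applies to elements $g'^{\,j(i)}g^i$ for infinitely many $i$. Two of them coincide, so $g'\in E(g)$. Thus the axes of non-commuting elements diverge in all directions. By hyperbolicity we can find where they diverge, and so bound $i,j$ in the equation $d(g^{-i}x,g'^jx)=d(x,ux)$. This gives (iii).
\end{proof}

\begin{prop}\label{Btame}
Let $B$ be tame. Let $B'$ be the free product of $B$ with a free group, or let $B'=\langle B,z\mid zhz^{-1}=a\rangle$, where $h$ and $a$ are essential, generate their commensurators, and $h$ is not conjugate to $a^{\pm1}$. Then $B'$ is tame. Essential elements of $B$ stay essential and keep their commensurators.
\end{prop}

\begin{proof}
By (iii) and normal forms, we can compute in the Bass--Serre tree. Distinct edges at a vertex have stabilizers intersecting trivially, and edge groups are closed under roots in vertex groups. So a nontrivial elliptic element fixes just one vertex or just one edge, and its nontrivial powers have the same fixed set. Nontrivial elements of $\varphi(L)$ fix no edge. This gives malnormality, the last assertion, and (i). It also shows that two elements of $B$ are conjugate in $B'$ exactly when they are conjugate in $B$, or are conjugate in $B$ to $h^n$ and $a^n$ for some $n$.

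Suppose that an essential element $g$ fixes a vertex but not an edge $e$ at that vertex. We can solve $g^ie=e'$, since this is an equation as in (iii) in the vertex group. Taking for $g$ a generator of an edge group, we can find the unique element, if any, carrying one given path of two edges to another. An element carrying one axis to another can be normalized to carry a fixed such path to one of finitely many. As before, this gives (ii) for hyperbolic elements and shows that their commensurators are cyclic. Two hyperbolic elements whose axes share a ray commute, since their commutator fixes a ray.

The equation $g^i=u$ is solved in $B$ or by translation length. It remains to find $i$ in $g^ig'^j=u$. If $g$ and $g'$ fix a common vertex, we work in its stabilizer. Otherwise let $A,A'$ be their fixed sets or axes, so that $g^iA'=uA'$. Suppose that $g$ is hyperbolic. There is no solution if $ug'u^{-1}$ commutes with $g$. If it does not, then $A'$ and $uA'$ project to computable bounded segments of $A$, which determine $i$. Suppose that $g$ is elliptic. The edges in the convex hull of $A\cup A'$ that meet $A$ but do not lie in it form a finite nonempty set. Then $g^i$ must carry this set to the corresponding set for $uA'$, and the previous paragraph finds $i$.
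\end{proof}

\section{Projections and Descendants}\label{descent}

In this section we show that pulling words back through $\varphi$ must come to an end, provided that the stages satisfy three conditions (V), (W) and (J). Statements about $B_s(L)$ also apply to $\bar B_s(L)$.

\subsection{Projections}

Let $C$ be a chamber of $\Sigma(L)$ and $z$ a vertex other than its center. The directions at the center that point towards $z$ form a simplex $\sigma_C(z)$ of $C\cong\Delta_L$. Order the vertex types with the apex last, and let $\pi_C(z)$ be the first vertex of $\sigma_C(z)$. Distances $d$ in $C$ refer to the edge lengths of $\Delta$.

The Cayley graph of $B_0(L)$ is a tree-like union of copies of $Y_L$ and single edges. Each coset of $\varphi(L)$ is the set of apex vertices of one chamber in one of these copies, and we use the same name $C$ for both. We extend $\pi_C$ to $B_0(L)$ by first projecting to the copy containing $C$.

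Suppose that $B_s(L)$ is an HNN extension of $B_{s-1}(L)$, from a stage (F) or (H). An element outside the coset of $B_{s-1}(L)$ containing $C$ determines a first edge in the Bass--Serre tree. This edge is attached along a point, or along a coset of $\langle h\rangle$ or $\langle a\rangle$. We choose a point in each such coset, equivariantly for the stabilizer of $C$, and give our element the projection of that point. The equivariant choice is possible if $B_{s-1}(L)$ is tame and $h,a$ are essential. For $g\in B_s(L)$ put
\[
\|g\|=\sup_{p,C}d(\pi_C(p),\pi_C(pg)).
\]
This is subadditive and is unchanged by later stages.

Each stage $s$ of kind (H) will come with a number $\kappa_s$. We call it \emph{valid over $L$} if, in both $B_{s-1}(L)$ and $\bar B_{s-1}(L)$,
\begin{itemize}
\item $h$ is essential, generates $E(h)$, and is not conjugate to $a^{\pm1}$;
\item every $\pi_C$ maps every coset of $\langle h\rangle$ or $\langle a\rangle$ to a set of diameter at most $\kappa_s$.
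\end{itemize}
Other stages are always valid and have $\kappa_s=0$. If $L$ is torsion-free and the first $s$ stages are valid over $L$, then $B_s(L)$ is tame by Propositions \ref{Qtame} and \ref{Btame}.

The \emph{cost} $\Psi(y)$ of a letter is its weight, except that the letters of the $k$th cycle have a common cost $\gamma_k$, no larger than their weights. The cost of a word is the sum over its letters. We require:
\begin{itemize}
\item[(W)] Each letter introduced at a stage $s$ not of kind (F) has cost at least $b_s$. Here $b_s$ is the maximum of $\kappa_1+\dots+\kappa_s$, the weights of the letters in the words $h$ of the stages up to $s$, and the bound on $\|h\|$ that Lemma \ref{lip} gives for the word $h$ of stage $s$.
\end{itemize}
In the next three lemmas the groups $L,L'$ are torsion-free, the stages used are valid over them, and (W) holds.

\begin{lem}\label{lip}
The map $\pi_C$ is equivariant for the stabilizer of $C$, is the identity on the coset $C$, and is constant on every other coset of $\varphi(L)$. Every letter $y$ not in a cycle has $\|y\|\le2\omega(y)$. Hence a bound on $\|g\|$, independent of $L$, can be computed from a word for $g$.
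\end{lem}

\begin{proof}
Crossing a $v$-edge changes $\sigma_C$ at most by adding or removing the vertex belonging to its hyperplane. If $v$ is the apex, then $\pi_C$ does not change. The elements of another coset in the same copy of $Y_L$ are joined to their center by apex edges, so they all have the same projection. Cosets elsewhere project to a point by definition.

The code of a $Y$-letter $y$ contains the clock and tape lengths of its label in binary. So if $y$ is a $v$-edge, the choice of the $s_i$ gives that $v$ and its neighbors have weight at most $\omega(y)+1$. Thus $\|y\|\le2\omega(y)$. Spare letters and letters of kind (F) have $\|y\|=0$. Letters of kinds (H) and (D) have $\|y\|\le\kappa_s$ and $\|y\|=\|h\|$, respectively, and (W) applies inductively. A letter of a cycle equals a word in earlier letters.
\end{proof}

\begin{lem}\label{bounded}
Given an essential $g\in B_s(L)$, we can compute with the oracle a bound on the diameters of all the sets $\pi_C(p\langle g\rangle)$.
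\end{lem}

\begin{proof}
Compute a conjugate $g'=q^{-1}gq$ of one of two kinds. Either $g'$ lies in some $B_{s'}(L)$ and is hyperbolic on the tree used to define $\pi_C$ there, or its powers lie along an axis in a copy of $\Sigma(L)$. The projection of $p\langle g'\rangle$ is a point unless this coset lies in the same coset of $B_{s'}(L)$, respectively the same copy of $\Sigma(L)$, as $C$.

In a tree, the direction in which the $j$th point of a hyperbolic orbit is seen from a given vertex changes at most twice, counting the vertex itself as a direction. In $\Sigma(L)$, a geodesic line crosses at most six hyperplanes adjacent to a given center, since those separating the center from either end form a simplex. So $\pi_C(pg'^j)$ changes at most six times, and the diameter for $g$ is at most $6\|g'\|+2\|q\|$.
\end{proof}

\begin{lem}\label{kernel}
Let $L$ be a marked quotient of $L'$, and let the word $w$ be trivial in $B(L)$ but not in $B(L')$. Then there are a chamber $C$ for $B(L')$ and a nontrivial element $u$ of its stabilizer, trivial in $B(L)$, with
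\[
d(\pi_C(1),u\pi_C(w))\le\lambda\Psi(w).
\]
\end{lem}

\begin{proof}
Let $s$ be the last stage not of kind (F) that has a letter in $w$, or $s=0$ if there is none. Expand the letters of kinds (D) and (C), keeping each $\varphi(x_i)$ as a single step in a coset of $\varphi(L)$. We get a path whose stable letters of kind (H) come from stages up to $s$. By (W), its $Y$-letters have weight at most $\Psi(w)$. The same holds for the expanded words $h$ of the stages up to $s$.

We descend through the stages with a pair of distinct elements that have the same image in $B(L)$ and are joined by such a path, starting with $1$ and $w$. Consider a stage $s'$ of kind (F) or (H). If the pair lies in one coset of $B_{s'-1}(L')$, we keep it. Otherwise the geodesic between them in the Bass--Serre tree maps to a closed path, so two consecutive edges have the same image. In the vertex space between these edges, choose a point of each attaching set, with the same image. This is the new pair. For chambers in this vertex space, each projection has moved by at most $\kappa_{s'}$. In both cases we replace the excursions of the path out of the vertex space by powers of $h$ or $a$. Doing the same in the tree-like Cayley graph of $B_0(L')$, we reach distinct vertices $z,z'$ of one copy of $Y_{L'}$ with the same image. The two projections have moved by at most $2(\kappa_1+\dots+\kappa_s)\le2\Psi(w)$ in total. Every non-apex hyperplane separating $z$ from $z'$ is crossed by a $Y$-letter of the path, so its vertex has weight at most $2\Psi(w)$.

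The CAT(0) geodesic from $z$ to $z'$ maps to a closed path in $\Sigma(L)$, which cannot be a local geodesic. The map is a local isometry away from the centers. So the geodesic passes through the center of a chamber $C$, with directions at distance at least $\pi$ in $\Delta_{L'}$ and less than $\pi$ in $\Delta_L$. These directions lie in $\sigma_C(z)$ and $\sigma_C(z')$. Hence there is a deck transformation $u\ne1$ of $\Delta_{L'}\to\Delta_L$ such that $\pi_C(z)$ and $u\pi_C(z')$ are joined by a simple path of at most $r$ edges.

The hyperplanes of both simplices separate $z$ from $z'$. So each end of this path is an apex or has weight at most $2\Psi(w)$. By Lemma \ref{fine}(b) the path contains at most one apex, and elsewhere weights change by at most one along an edge. Its length is thus at most $r(r+2)\Psi(w)$, and $r(r+2)+2\le\lambda$.
\end{proof}

\subsection{Descendants}

Consider sequences $\bL=(L_0,L_1,\dots)$ of torsion-free marked quotients of $P_0$ in which $c=1$ in $L_{j+1}$ implies $c=1$ in $L_j$. Let $\cK_s$ be the set of those for which, for every $j$, the letters define an embedding into $L_j$ of $\bar B_s(L_{j+1})$ or $B_s(L_{j+1})$, according as $c$ is trivial in $L_j$ or not. Put $\cK=\bigcap_s\cK_s$. These sets are invariant under the shift, and for $\bL\in\cK$ we have embeddings $\varphi\colon L_{j+1}\to L_j$. We require:
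\begin{itemize}
\item[(V)] All stages are valid over $L_0$ for every $\bL\in\cK$.
\end{itemize}

In a cycle, say that the initial end of the edge $x_i$ has \emph{index} $i$ and that its terminal end has index $*$. Put $h_*=1$ and $*+1=*$. For an index $\alpha$ let
\[
\eta_{\alpha,d}=h_\alpha\varphi(h_{\alpha+1})\cdots\varphi^{d-1}(h_{\alpha+d-1}),
\]
so that $x_i=\eta_{i,d}\varphi^d(x_{i+d})$. Put $D_k=2^{k+4}\gamma_k$ and $D_0=0$. Our last requirement is:
\begin{itemize}
\item[(J)] The $k$th cycle has $\gamma_k>D_{k-1}$ and comes with a number $d_k\ge2$. Its letters have weight at least $d_kD_k$. Let $u$ be a word of cost at most $D_k$ with no letter of this cycle, let $\alpha,\beta$ be indices, and let $\bL\in\cK$. If $\eta_{\alpha,d_k}^{-1}u\,\eta_{\beta,d_k}\in\varphi^{d_k}(L_{d_k})$ in $L_0$, then $\alpha=\beta$ and $u=1$ in $L_0$.
\end{itemize}
Assume (V), (W) and (J) for the rest of this section, and fix $\bL\in\cK$.

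\begin{defn}
A cyclic word $w'$, read in $L_1$, is a \emph{descendant} of a cyclic word $w$, read in $L_0$, if some occurrences of cycle letters $x_i^{\pm1}$ in $w$ are assigned distinct \emph{heirs} $x_{i+1}^{\pm1}$ in $w'$, in the same cyclic order, such that:
\begin{enumerate}[(1)]
\item the letters of $w'$ that are not heirs have total weight at most $\Psi(w)/4$;
\item if two occurrences with heirs (possibly the same one) are separated by a subword $u$, and their ends facing $u$ have indices $\alpha,\beta$, then the subword $u'$ separating the heirs satisfies $\varphi(u')=h_\alpha^{-1}uh_\beta$ in $L_0$.
\end{enumerate}
It is \emph{reduced} if it is not freely trivial and no proper nonempty cyclic subword is trivial in $L_1$.
\end{defn}

\begin{lem}\label{exist}
\begin{enumerate}[(a)]
\item If $w$ is conjugate in $L_0$ to $\varphi(v)\ne1$, then $w$ has a reduced descendant conjugate to $v$ in $L_1$.
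\item Let $\bL'\in\cK$ map termwise onto $\bL$, with $c$ trivial in the same terms. If $w$ is trivial in $L_0$ but not in $L_0'$, then $w$ has a reduced descendant that is trivial in $L_1$ but not in $L_1'$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), let $C$ be the chamber stabilized by $w$. In (b), take $C$ from Lemma \ref{kernel}. Write each cycle letter of $w$ as $h_i\varphi(x_{i+1})$, and project the path from $1$ to $w$ to $C$, step by step. A step $\varphi(x_{i+1})$ lying in the coset $C$ is kept and gives an heir. Such a step in another coset projects to a point. By Lemma \ref{lip} and (W), the other steps give paths of total length at most $2\Psi(w)$.

In (a), the image of the projected path in $\Delta$ is closed by equivariance, and it represents the class of $v$. In (b), we close it by a path of length at most $\lambda\Psi(w)$, obtaining a nontrivial class in the kernel of $L_1'\to L_1$. Apply \eqref{short} to the parts between the heirs, or to the whole loop if there are none. This gives a cyclic word $w'$ satisfying (1). Condition (2) holds for consecutive heirs because $\pi_C$ is the identity on $C$. For the one gap containing the closing path in (b), it follows from the other gaps, since $w=1$ in $L_0$ and $w'=1$ in $L_1$. The general case follows by multiplying.

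Deleting a subword that is trivial in $L_1$ preserves (1) and (2). In (a) we delete such subwords as long as possible. In (b), the complement of such a subword is also trivial in $L_1$. One of the two is nontrivial in $L_1'$, and we keep that one and repeat.
\end{proof}

\begin{prop}\label{stop}
There is no infinite sequence $w_0,w_1,\dots$ in which each $w_{j+1}$, read in $L_{j+1}$, is a reduced descendant of $w_j$, read in $L_j$.
\end{prop}

\begin{proof}
For $j\ge1$ put $\Psi_j=\Psi(w_j)$, and let $\nu_k(j)$ count the occurrences in $w_j$ of letters of the $k$th cycle. Say that such an occurrence \emph{survives} if it has a line of heirs reaching $w_{j+d_k}$.

The initial end of each occurrence faces the next such occurrence on that side, possibly itself, across a subword $u$. If $\Psi(u)\le D_k$, they do not both survive. Otherwise, iterating (2) and applying (J) would give a subword $x_i^{-1}ux_i$ with $u=1$ in $L_j$, which a reduced word cannot contain. Each occurrence and each gap is faced by at most two initial ends, and at most $\Psi_j/D_k$ gaps cost more than $D_k$. So the number $q$ of survivors satisfies $q\le2(\nu_k(j)-q)+2\Psi_j/D_k$.

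By (1), at most $\Psi_i/(d_kD_k)$ occurrences in $w_{i+1}$ are not heirs. Therefore
\[
\nu_k(j+d_k)\le\frac23\nu_k(j)+\frac{\Psi_j}{D_k}+\frac1{d_kD_k}\sum_{i=j}^{j+d_k-1}\Psi_i,
\]
while $\nu_k(j)\le\nu_k(1)+\sum_{1\le i<j}\Psi_i/(d_kD_k)$ for $j\le d_k$. Let $S=\Psi_1+\dots+\Psi_T$. Summing these bounds for $\nu_k(1),\dots,\nu_k(T)$ gives
\[
\gamma_k\sum_{j=1}^T\nu_k(j)\le3\gamma_kd_k\nu_k(1)+\frac{6\gamma_k}{D_k}S=3\gamma_kd_k\nu_k(1)+\frac38\,2^{-k}S.
\]
The letters of $w_{j+1}$ outside the cycles cost at most $\Psi_j/4$. Hence
\[
S\le\Psi_1+3\sum_k\gamma_kd_k\nu_k(1)+\Bigl(\frac14+\frac38\Bigr)S.
\]
The sum over $k$ is finite, so $S$ is bounded independently of $T$. But $S\ge T$.
\end{proof}

Let $\bP_\ell=(P_\ell,P_{\ell-1},\dots,P_1,P_0,P_0,\dots)$ and $\bP_\infty=(P,P,\dots)$.

\begin{cor}\label{rigid}
\begin{enumerate}[(a)]
\item We have $\cK=\{\bP_\ell\mid0\le\ell\le\infty\}$, and $X_\infty$ is aspherical.
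\item For $\bL\in\cK$, no nontrivial element of $L_0$ is conjugate into $\varphi^d(L_d)$ for every $d$.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition \ref{aspherical}, $\bP_0\in\cK$. Suppose that $\bP_\ell\in\cK$ and $X_\ell$ is aspherical. By (V), all stages are valid over $P_\ell$. So \eqref{fixed} and Proposition \ref{aspherical} give the same statements for $\ell+1$. Thus the union $X_\infty$ is aspherical. Each word $h$ of a stage (H) has infinite order in every $P_\ell$, hence in their direct limit $P$, and hence in $\bar B_{s-1}(P)$. So each $\bar B_s(P)$ embeds in $P$, and $\bP_\infty\in\cK$.

Conversely, let $\bL\in\cK$, and let $\ell$ be the number of its terms in which $c$ is trivial. Then $\bP_\ell$ maps termwise onto $\bL$. If one of these maps had a kernel, repeated use of Lemma \ref{exist}(b) would contradict Proposition \ref{stop}.

For (b), such an element is conjugate to some $\varphi(v)$. By malnormality, $v$ has the same property for the shifted sequence. Repeated use of Lemma \ref{exist}(a) contradicts Proposition \ref{stop}.
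\end{proof}

\section{Finiteness of the Classifying Space $\uueg$}\label{final}

In this section we specify $\cA$ and prove the results of the introduction.

\subsection{The algorithm}

From its input, $\cA$ can compute the cells of $X$, $\Delta$ and $Y$, the weights, and $\varphi$. These are finite computations with the instruction table. In particular it can enumerate the relations of $P_0$ and of $G$.

The set $\cK_0$ is effectively closed by Propositions \ref{Qtame} and \ref{Btame}. The algorithm will only perform a stage $s+1$ that is valid over $L_0$ for every $\bL\in\cK_s$. By shift invariance, the word problems of $B_{s+1}(L_j)$ and $\bar B_{s+1}(L_j)$ are then uniformly decidable from $\bL$ on $\cK_s$. So $\cK_{s+1}$ is effectively closed as well, with a description known to $\cA$.

The algorithm treats in turn all words $g$ of non-negative degree in the letters and $t$. While treating $g$ it keeps introducing the first unused reserve letter by a stage (F), and it does so at least once. In parallel it runs three searches, in which $s$ denotes the current stage and $h$ uses only letters already available.
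\begin{enumerate}[(I)]
\item Search for a derivation that $g$ is conjugate in $G$ to a power of $a$ or $t$.
\item Search for a word $h$ with $\chi(h)=1$, a derivation that $g$ is conjugate in $G$ to a power of $h$, and a number $\kappa$ for which it is confirmed on $\cK_s$ that the stage (H) with these data is valid over $L_0$. The test uses tameness and the bound of Lemma \ref{bounded}.
\item Search for $h$ and $n\ge1$, a derivation that $g$ is conjugate in $G$ to a power of $ht^n$, and a number $d_k$ for which the implication in (J) is confirmed on $\cK_s$ for the cycle given by $h$ and $n$. Here $k$ is the number of the next cycle, and $\gamma_k=\max(b_{s+1},D_{k-1}+1)$.
\end{enumerate}
In (III) the words $u$ to be tested form a known finite set. They involve only earlier cycles and letters of weight at most $D_k$, and such letters will never belong to a later cycle. Membership in $\varphi^d(L_d)$ is decided by applying tameness $d$ times. Such a test waits until all the letters it meets have been introduced.

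As soon as one search succeeds, $\cA$ performs the corresponding stage, if any, and moves to the next word. For the new letters and the diagonals it picks unused reserve letters that are heavy enough for (W) and (J). This is possible because $\omega(z_i)\to\infty$. Stages (F) inserted during a search affect neither validity nor the value of $b_{s+1}$.

Thus (V), (W) and (J) hold \emph{whether or not} every word is eventually dealt with, and Section \ref{descent} applies in either case. In particular $\varphi$ is injective on $P$, and $G$ is an ascending HNN extension of $P$.

Given $h$, $n$ and an index $\alpha$, let $\xi_\alpha$ be the end of the Bass--Serre tree of $G$ defined by the ray $(\eta_{\alpha,d}t^dP)_{d\ge0}$. Then $t$ fixes $\xi_*$ and $ht^n$ fixes $\xi_0$, and
\begin{equation}\label{ends}
\xi_0=\eta_{0,i}t^i\xi_i\qquad(0\le i<n).
\end{equation}

\begin{lem}\label{stab}
The degree is injective on the stabilizer of each $\xi_\alpha$. In particular the stabilizer of $\xi_*$ is $\langle t\rangle$.
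\end{lem}

\begin{proof}
An element of degree zero fixing $\xi_\alpha$ fixes all but finitely many vertices of the ray. So it lies in $\eta_{\alpha,d}\varphi^d(P)\eta_{\alpha,d}^{-1}$ for all large $d$. It is trivial by Corollary \ref{rigid}(b).
\end{proof}

\begin{prop}\label{total}
For every word $g$, one of the three searches succeeds.
\end{prop}

\begin{proof}
Suppose that $\cA$ treats $g$ forever. From then on all stages are of kind (F), and (I) fails, so $g\ne1$. A test that answers yes on all of $\cK$ does so on an open set. By compactness it is then confirmed on some $\cK_s$. By Corollary \ref{rigid}(a), it therefore suffices to check (II) or (III) on the sequences $\bP_\ell$.

Suppose that $g$ has degree zero. Then it is conjugate into $P$. By Corollary \ref{rigid}(b), it is conjugate in $G$ to an essential element of $P=\bar B(P)$, hence to a power of an essential element $h$ generating $E(h)$. Since (I) fails, $h$ is not conjugate to $a^{\pm1}$. Multiplying the word $h$ by a power of $c$, we arrange that $\chi(h)=1$. The groups $B_s(P_\ell)$ and $\bar B_s(P_\ell)$ map to $P$, taking $\varphi(P_\ell)$ into $\varphi(P)$. So for large $s$, in each of them $h$ is essential, is not a proper power, and is not conjugate to $a^{\pm1}$. By compactness, the bounds computed in Lemma \ref{bounded} have a maximum $\kappa$. Hence (II) succeeds.

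Suppose that $g$ has positive degree. Choose a root of $g$ of least positive degree $n$, and conjugate it to the form $ht^n$ with $h\in P$. Let $u$ be a word such that, for some $\bL=\bP_\ell$,
\begin{equation}\label{persist}
\eta_{\alpha,d}^{-1}u\,\eta_{\beta,d}\in\varphi^d(L_d)
\end{equation}
for all $d$. Then the same holds in $P$, so $u\xi_\beta=\xi_\alpha$. If exactly one of $\alpha,\beta$ is $*$, then \eqref{ends} and Lemma \ref{stab} show that $ht^n$ is conjugate to $t^n$, and (I) succeeds. If $\alpha,\beta$ are distinct elements of $\{0,\dots,n-1\}$, then by \eqref{ends} an element of degree $\alpha-\beta$ fixes $\xi_0$. By Lemma \ref{stab}, $ht^n$ is then a proper power, contrary to the choice of $n$. So $\alpha=\beta$, and $u=1$ in $L_0$ by Corollary \ref{rigid}(b).

If \eqref{persist} fails for some $d$, it fails for all larger $d$. There are finitely many triples $(u,\alpha,\beta)$ to test, and $\cK$ is compact. So a single $d_k$ works for all of them, and (III) succeeds.
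\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem A]
By Proposition \ref{finite} and Corollary \ref{rigid}(a), $G$ is the fundamental group of the finite aspherical $2$-complex $N$. By Proposition \ref{total} and the relations of stages (H) and (C), every element of $G$ is conjugate to a power of $a$ or $t$. Both have infinite order. The degree shows that no nontrivial element is conjugate into both subgroups.

Suppose that $ut^iu^{-1}=t^j$ with $i\ne0$. Then $i=j$, so $u$ fixes the attracting end $\xi_*$ of $t$. Hence $u\in\langle t\rangle$ by Lemma \ref{stab}.

Suppose that $ua^iu^{-1}=a^j$ with $i\neq0$. Write $u=t^{-d}pt^{e}$ with $p\in P$ and $d,e\ge0$, so that $p\varphi^e(a^i)p^{-1}=\varphi^d(a^j)$. If $d,e>0$, malnormality gives $p\in\varphi(P)$, and we can lower both exponents. So we may assume that one of them is zero. Since nontrivial powers of $a$ are essential in $P$, both are zero. Then $u\in E(a)=\langle a\rangle$ by Proposition \ref{Btame}.
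\end{proof}

\begin{proof}[Proof of Theorem B]
The model is given by Lemma \ref{model}. The group $G$ maps onto $\Z$ with infinite kernel, so it is not virtually cyclic. A finite model of dimension at most one is a tree. A group acting on it is finitely generated, and all its elements are elliptic. So it fixes a point \cite[I.6.5]{Se} and is virtually cyclic.
\end{proof}

\begin{proof}[Proof of Corollaries C and D]
The model of Lemma \ref{model} is also a finite model for $E_{\mathcal Cyc}G$. Its quotient is $N$ with two discs attached. By Proposition \ref{finite} this has Euler characteristic at least three, so it is not contractible.

Conjecture A holds for hyperbolic groups \cite[Corollary 12]{JPL}, so $G$ is not hyperbolic. If $yx^py^{-1}=x^q$ with $x\ne1$ and $p,q\ne0$, then malnormality puts $x$ and $y$ in one cyclic subgroup. So $G$ has no Baumslag--Solitar subgroup.
\end{proof}

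\end{document}
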